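\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand\R{{\mathbf R}}
\newcommand\Z{{\mathbf Z}}
\newcommand\E{{\mathbf E}}
\renewcommand\P{{\mathbf P}}
\newcommand\rank{\operatorname{rank}}
\newcommand\spn{\operatorname{span}}
\newcommand\dist{\operatorname{dist}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\begin{document}

\title[The inverse Littlewood-Offord problem]{On the inverse Littlewood-Offord problem for exponentially small probabilities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The concentration probability $\rho$ of a random subset sum is shown to be determined, up to a constant factor in the exponent, by the lattices of integer relations among the summands. In particular there are at most $\rho^{-C}$ distinct subset sums, where $C$ is an absolute constant. We also extend the optimal inverse Littlewood-Offord theorem of Nguyen and Vu from $\rho\ge n^{-C}$ to $\rho\ge e^{-cn}$. Both results hold in every abelian group.
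\end{abstract}

\section{Introduction}

Let $A=(a_1,\dots,a_n)$ be a sequence in an abelian group $G$, and let $x_1,\dots,x_n$ be independent and uniform on $\{0,1\}$. Put
$$\rho(A):=\sup_{a\in G}\P(x_1a_1+\dots+x_na_n=a).$$
For real $a_i$, random signs give the same number. Sharpening a bound of Littlewood and Offord, Erd\H{o}s \cite{E} proved that nonzero real numbers satisfy
$$\rho(A)=O(n^{-1/2}).$$

The inverse problem, introduced by Tao and Vu \cite{TV1,TV2}, asks for a description of the sequences with a given concentration probability. For polynomial probabilities the best answer is stated in terms of generalized arithmetic progressions (GAPs).

\begin{theorem}[Nguyen and Vu \cite{NV}]\label{thm:NV}
Fix $C>0$ and $0<\epsilon<1$. Let $A$ be a real sequence with $\rho(A)\ge n^{-C}$, and let $n^\epsilon\le n'\le n$. Then all but $n'$ terms of $A$ lie in a proper symmetric GAP $P$ of rank $r=O_{C,\epsilon}(1)$ with
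$$|P|=O_{C,\epsilon}\big(\rho(A)^{-1}n'^{-r/2}\big).$$
\end{theorem}

Nguyen \cite{Ng} combined this result with a counting argument to study the random $(0,1)$ matrix $Q_n$ whose rows are independent and have sum $n/2$. He obtained
$$\P(Q_n\mbox{ is singular})=O(n^{-C}).$$
The bound is polynomial because the hypothesis of Theorem \ref{thm:NV} is. His conjectured value $(1/2+o(1))^n$ was later confirmed by Jain, Sah and Sawhney \cite{JSS1}, following work of Tikhomirov \cite{Ti} on matrices with independent entries (see \cite{HSW} for the latest result on that model). The proofs in \cite{JSS1,Ti} go around the inverse problem and do not describe the concentrated sequences.

Several substitutes for Theorem \ref{thm:NV} are available for small probabilities. Rudelson and Vershynin \cite{RV} give a one-dimensional Diophantine approximation. Ferber, Jain, Luh and Samotij \cite{FJLS} count the concentrated sequences. It is also known that a real sequence lies in the $\{0,\pm1\}$-span of $d\le\log_2(1/\rho(A))$ numbers \cite{TV1}; see \cite{EGZ} for related consequences of Arak's inequalities. This last structure does not account for the size of $\rho(A)$, since such a span may contain sequences whose concentration probability is $O(d/n)^{d/2}$.

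A basic test for an inverse theorem is to bound the set $\Sigma(A)$ of all subset sums. Clearly $|\Sigma(A)|\ge1/\rho(A)$. In their work on bin packing, Nederlof, Pawlewicz, Swennenhuis and W\k{e}grzycki \cite{NPSW} proved a converse of the form
$$\rho(A)\ge2^{-\epsilon n}\quad\Longrightarrow\quad|\Sigma(A)|\le2^{\delta(\epsilon)n},$$
where $\delta(\epsilon)\to0$ as $\epsilon\to0$. Jain, Sah and Sawhney \cite{JSS2} obtained $\delta(\epsilon)=O(\sqrt\epsilon)$ and conjectured that the true dependence is linear.

Our first result is an inverse theorem with no restriction on $\rho(A)$ and no exceptional terms. Let
$$L(A):=\{z\in\Z^n: z_1a_1+\dots+z_na_n=0\},\qquad
\Delta(A):=\min_{L\subset L(A)}2^{\,n-\rank L}\det L.$$
The minimum is over all sublattices, and $\det L$ is the covolume of $L$ in its span. For real $A$, this is the least value of $2^r\sqrt{\det UU^T}$ over the integer $r\times n$ matrices $U$ of rank $r$ whose row space contains $(a_1,\dots,a_n)$.

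\begin{theorem}[Main result, I]\label{thm:one}
There is an absolute constant $C$ such that every finite sequence $A$ in an abelian group satisfies
$$\rho(A)^{-1}\le|\Sigma(A)|\le\Delta(A)^2\le\rho(A)^{-C}.$$
\end{theorem}

In particular $\delta(\epsilon)=O(\epsilon)$. The sequence $(1,\dots,1)$ shows that the exponent in $|\Sigma(A)|\le\rho(A)^{-C}$ is at least $2$. We do not determine its best value.

Counting arguments need the exponent $1$ of Theorem \ref{thm:NV}. To keep this exponent when the rank grows, we use ellipsoids in place of boxes, as is natural in Freiman-type theorems \cite{LR,M}. Let $\Gamma=\Z^r\times T$, with $T$ a finite abelian group, and let $\phi:\Gamma\to G$ be a homomorphism. Let $\|\cdot\|$ be any Euclidean norm on $\R^r$, extended to $\Gamma$ by ignoring the second factor. Put
$$B_t:=\{\gamma\in\Gamma:\|\gamma\|\le t\},\qquad P_t:=\phi(B_t).$$
We call $P=P_1$ an \emph{ellipsoidal progression} of rank $r$. It is \emph{proper} if $\phi$ is injective on $B_1$. When $G$ is torsion-free, properness forces $T=0$.

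\begin{theorem}[Main result, II]\label{thm:two}
There are absolute constants $C,C_0$ with the following property. Let $A$ be a finite sequence in an abelian group with $\rho(A)\ge\rho>0$. Put $k:=\log(e/\rho)$, let $n'\ge C_0k$, and put
$$R:=1+\frac{k}{\log(n'/k)}.$$
\begin{itemize}
\item[(a)] All but at most $n'$ terms of $A$ lie in a proper ellipsoidal progression $P$ of rank $r\le CR$ such that
$$|P_t|\le C^R\rho^{-1}\Big(\frac{R+t^2}{n'}\Big)^{r/2}\qquad\mbox{for all }t\ge1.$$
\item[(b)] If $n'\ge C_0k\log^4(2k)$, then all but at most $n'$ terms of $A$ lie in a proper ellipsoidal progression $P$ of rank $r\le CR$ such that
$$|P|\le2\rho^{-1}\beta^{r/2},\qquad\mbox{where }\ \beta:=\frac{CR\log^2(2R)}{n'}\le1.$$
\end{itemize}
\end{theorem}

If $\rho\ge n^{-O(1)}$ and $n'\ge n^\epsilon$, then $R$ is bounded and we recover the rank and size bounds of Theorem \ref{thm:NV}. Part (a) continues to apply, with $n'=n/2$ say, down to $\rho=e^{-cn}$. Its loss $C^R$ is $O(\rho^{-o(1)})$ whenever $k=o(n')$. To our knowledge, no earlier result gives such bounds at probability $\exp(-n^{c})$, however small $c>0$ is.

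The rank bound has the right order, as one sees by taking $n'=n/2$ and $n/d$ copies of each of $d$ rationally independent numbers. The structure in (a) also accounts for the size of $\rho$. Indeed, by Markov's inequality the difference of two independent random subset sums of $n$ elements of $P$ lies in $P_{\sqrt n}$ with probability at least $1/2$. So when $n'=n/2$, \emph{every} sequence of $n$ elements of $P$ has concentration probability at least $e^{-O(R)}\rho$.

Section \ref{sec:tools} states the results we quote and outlines the method. Section \ref{sec:lemmas} contains the lemmas. The two theorems are proved in Sections \ref{sec:one} and \ref{sec:two}. Section \ref{sec:cons} gives a version with GAPs, a counting result, and an extension of the inverse theorem of \cite{Ng}.

\medskip
{\bf Notation.} Logarithms are natural unless a base is shown. From now on all implied constants are absolute. We write $|y|$ for the norm of a vector in a Euclidean space and $\|y\|_{\R/\Z}$ for the distance from a real number to the nearest integer. The zero lattice has determinant $1$. We always assume, as we may, that $A$ generates $G$.

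\section{The main tools}\label{sec:tools}

For a discrete subset $S$ of a Euclidean space, put
$$\Theta(S):=\sum_{y\in S}e^{-\pi|y|^2}.$$
Let $\Lambda$ be a lattice of rank $d$, and let $\Lambda^*$ be its dual inside $\spn\Lambda$. A sublattice $\Lambda'$ is \emph{primitive} if $\Lambda'=\Lambda\cap\spn\Lambda'$. In that case $\Lambda/\Lambda'$ denotes the projection of $\Lambda$ orthogonally to $\Lambda'$. A lattice is \emph{stable} if its determinant is $1$ and all its sublattices have determinant at least $1$. The following facts are standard; see \cite{Gr} and \cite[Section 2]{RS}.

\begin{itemize}
\item[(F1)] By Poisson summation, $\Theta(\Lambda)=\Theta(\Lambda^*)/\det\Lambda$ and $\Theta(\Lambda+x)\le\Theta(\Lambda)$. Also $\Theta(\alpha\Lambda)\le\alpha^{-d}\Theta(\Lambda)$ for $0<\alpha\le1$.
\item[(F2)] If $\Lambda'$ is primitive, then $\det\Lambda=\det\Lambda'\det(\Lambda/\Lambda')$ and $\Theta(\Lambda)\le\Theta(\Lambda')\Theta(\Lambda/\Lambda')$.
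\item[(F3)] If $\Lambda'\subset\Lambda^*$ is primitive of rank $j$, then $\Lambda\cap(\Lambda')^\perp$ has rank $d-j$ and determinant $\det\Lambda\det\Lambda'$.
\item[(F4)] Only finitely many sublattices of $\Lambda$ have determinant below a given bound. Any two sublattices satisfy $\det(L+L')\det(L\cap L')\le\det L\det L'$.
\item[(F5)] There is a chain of primitive sublattices $0=\Lambda_0\subset\dots\subset\Lambda_l=\Lambda$ with $\Lambda_j/\Lambda_{j-1}=\alpha_jS_j$, where each $S_j$ is stable of positive rank and $\alpha_1<\dots<\alpha_l$.
\end{itemize}

The proof of Theorem \ref{thm:NV} applies a Freiman-type theorem to the $a_i$. We work on the Fourier side instead, where only a bound on dimension is needed. This bound is the weak polynomial Freiman-Ruzsa theorem over $\Z$. It is due to Gowers, Green, Manners and Tao \cite{GGMT}, using the reduction in \cite{GMT}.

\begin{theorem}\label{thm:PFR}
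Let $S\subset\Z^d$ be finite and nonempty, with $|S+S|\le K|S|$ and $K\ge2$. Then some affine subspace of dimension $O(\log K)$ contains at least $K^{-O(1)}|S|$ points of $S$.
\end{theorem}

We also use the reverse Minkowski theory of Regev and Stephens-Davidowitz.

\begin{theorem}\label{thm:RM}
Let $S$ be a stable lattice of rank $d\ge1$.
\begin{itemize}
\item[(i)] Every point of $\spn S$ is within distance $O(\sqrt d)$ of $S$.
\item[(ii)] If $t\ge10(\log d+2)$, then $\Theta(tS)\le3/2$.
\end{itemize}
\end{theorem}

Part (ii) is the main theorem of \cite{RS}. Part (i) combines two results. By \cite[Section 6]{RS}, the covering radius of $S$ is $O(\sqrt d)$ times the largest isotropic constant of a symmetric convex body of dimension at most $d$. By the solution of the slicing problem by Klartag and Lehec \cite{KL}, these constants are bounded.

For Theorem \ref{thm:one}, we use a correlation inequality of Ginibre \cite{Gi} to find many characters that are close to trivial on \emph{all} of the $a_i$. These characters lift to a set of small doubling in the dual of $L(A)$. The two theorems above then produce a sublattice of small rank and small determinant.

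For Theorem \ref{thm:two} we cannot afford to lose a power of $\rho$, and the argument has two steps.
\begin{itemize}
\item (Inverse Step) Replace $A$ by $O(k)$ of its terms, each with a wide Gaussian coefficient. This can be done without lowering the concentration probability, and the shorter sequence has a good lattice of relations.
\item (Extension Step) Choose the terms and the widths so that their best lattice of relations is as poor as possible. The progression obtained from this choice contains all but $n'$ terms of $A$.
\end{itemize}
The initial Fourier bound goes back to Hal\'asz \cite{H}, and the removal of $n'$ terms by averaging follows \cite{NV}. The Extension Step adapts the idea of growing a progression until it saturates \cite{TV1,TV2}, together with the reweighting argument for optimal designs \cite{KW}.

\section{Supporting lemmas}\label{sec:lemmas}

\subsection{Gaussian mass and determinants}
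Put $w(0):=1$ and $w(r):=(100\log(2r))^r$ for $r\ge1$.

\begin{lemma}\label{lem:mass}
Let $\Lambda$ be a lattice of rank $d$.
\begin{itemize}
\item[(i)] Some primitive sublattice $\Lambda'$ satisfies $\Theta(\Lambda)\le e^{O(d)}/\det\Lambda'$.
\item[(ii)] Some primitive sublattice $\Lambda'$ satisfies $\Theta(\Lambda)\le2w(\rank\Lambda')/\det\Lambda'$.
\end{itemize}
\end{lemma}

\begin{proof}(of Lemma \ref{lem:mass})
Take the chain in (F5), and write $d_j=\rank S_j$ and $r_j=\rank\Lambda_j$. By (F2),
$$\Theta(\Lambda)\le\prod_j\Theta(\alpha_jS_j),\qquad\det\Lambda_j=\prod_{i\le j}\alpha_i^{d_i}.$$

(i) Let $\mu_j$ be the covering radius of $S_j$. The Voronoi cell of $y\in S_j$ has volume $1$, and its points $x$ satisfy $|y|^2\ge|x|^2/2-\mu_j^2$. Integrating over the cells and using Theorem \ref{thm:RM}(i),
$$\Theta(S_j)\le e^{\pi\mu_j^2}\int e^{-\pi|x|^2/2}dx=e^{O(d_j)}.$$
By (F1), $\Theta(\alpha_jS_j)\le e^{O(d_j)}\max(1,\alpha_j^{-d_j})$. Take $\Lambda'=\Lambda_j$, where $j$ is the last index with $\alpha_j<1$, or $j=0$ if there is none.

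(ii) Put $t_i=10(\log r_i+2)$. Let $j$ be the last index with $\alpha_j\le2t_j$, or $j=0$ if there is none. For $i\le j$, (F1) and Theorem \ref{thm:RM}(ii) give
$$\Theta(\alpha_iS_i)\le(2t_j/\alpha_i)^{d_i}\Theta(2t_jS_i)\le(3t_j/\alpha_i)^{d_i}.$$
The product of these factors is at most $w(r_j)/\det\Lambda_j$. For $i>j$ we have $\alpha_i>2t_i$, and the nonzero vectors of $S_i$ have length at least $1$. Hence
$$\Theta(\alpha_iS_i)-1\le e^{-3\pi t_i^2}\big(\Theta(t_iS_i)-1\big)\le\frac1{4r_i^2}.$$
Since the $r_i$ are distinct, these factors have product at most $2$.
\end{proof}

\begin{lemma}[Sets of small doubling]\label{lem:doubling}
Let $S$ be a finite nonempty subset of a lattice $\Lambda$, with $|S+S|\le K|S|$ and $K\ge2$. Then there is a primitive sublattice $\Lambda'$ of rank $O(\log K)$ such that
$$\Theta(S)\le K^{O(1)}/\det\Lambda'.$$
\end{lemma}

\begin{proof}(of Lemma \ref{lem:doubling})
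Theorem \ref{thm:PFR} gives a set $S'\subset S$ with $|S'|\ge K^{-O(1)}|S|$ inside a translate of a subspace $V$ of dimension $O(\log K)$. Translates of $S'$ by points in different cosets of $V$ are disjoint. Thus $S$ meets at most $|S+S'|/|S'|\le K^{O(1)}$ cosets of $\Lambda\cap V$. By (F1), $\Theta(S)\le K^{O(1)}\Theta(\Lambda\cap V)$. Apply Lemma \ref{lem:mass}(i) to $\Lambda\cap V$.
\end{proof}

\begin{lemma}[Lattices without dense sublattices]\label{lem:sparse}
Let $\mu\ge4$ and $N\ge1$. Suppose that $\rank\Lambda\le N$, and that $\det\Lambda'\ge\mu^{\rank\Lambda'}$ for every sublattice $\Lambda'$. Then
$$\log\Theta(\Lambda)=O(1+N/\log\mu).$$
\end{lemma}

\begin{proof}(of Lemma \ref{lem:sparse})
Let $S_x=\{y\in\Lambda:|y|\le x\}$. Lemma \ref{lem:mass}(i) gives $\Theta(\mu^{-1}\Lambda)\le e^{O(N)}$, so $|S_{\mu\sqrt N}|\le e^{O(N)}$. Among the radii $x=2^j\sqrt N$ with $0\le j<\lfloor\log_2\mu\rfloor$, there is therefore one for which
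$$|S_x+S_x|\le|S_{2x}|\le e^{O(N/\log\mu)}|S_x|.$$
All sublattices have determinant at least $1$, so Lemma \ref{lem:doubling} gives $\log\Theta(S_x)=O(1+N/\log\mu)$. Finally $\Theta(\Lambda)\le2\Theta(S_x)$, because by (F1)
$$\Theta(\Lambda\setminus S_x)\le e^{-3\pi N/4}\Theta(\Lambda/2)\le e^{-3\pi N/4}2^N\Theta(\Lambda)\le\Theta(\Lambda)/2.\qedhere$$
\end{proof}

\subsection{A measure on the characters}
View the elements of the dual group $\widehat G$ as homomorphisms $\xi:G\to\R/\Z$, and let $d\xi$ be the Haar probability measure. Define
$$Q_i(\xi):=\tfrac12\sin^2(\pi\xi(a_i)),\qquad Q:=\sum_iQ_i,\qquad Z:=\int e^{-Q}d\xi,$$
and put
$$\langle f\rangle:=Z^{-1}\int fe^{-Q}d\xi,\qquad m_i:=\langle Q_i\rangle.$$
Fourier inversion and the inequality $|\cos u|\le\exp(-\frac12\sin^2u)$ show that $\rho(A)\le Z$. Jensen's inequality gives $e^{\langle Q\rangle}\le\langle e^Q\rangle=1/Z$. Thus
\begin{equation}\label{eq:Z}
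Z\ge\rho(A),\qquad\sum_im_i\le\log(1/\rho(A)).
\end{equation}

When $G$ is finite, put $\Lambda=L(A)^*$. The map $\xi\mapsto y=(\xi(a_i))_i$ identifies $\widehat G$ with $\Lambda/\Z^n$, and $|G|=\det L(A)$. Let $\mathcal C$ be the cone of functions $\sum_{z\in\Z^n}c_z\cos(2\pi z\cdot y)$ with $c_z\ge0$ and $\sum c_z<\infty$. It is closed under multiplication. The next lemma is Ginibre's inequality \cite{Gi}. We include its short proof.

\begin{lemma}\label{lem:ginibre}
If $G$ is finite and $f,g\in\mathcal C$, then $\langle f\rangle\ge0$ and $\langle fg\rangle\ge\langle f\rangle\langle g\rangle$.
\end{lemma}

\begin{proof}(of Lemma \ref{lem:ginibre})
The weight $e^{-Q}$ is proportional to $e^H$, where $H=\frac14\sum_i\cos(2\pi y_i)\in\mathcal C$. Functions in $\mathcal C$ have nonnegative Haar average, which proves the first assertion.

Let $y,y'$ be independent and uniform in the finite group $X=\Lambda/2\Z^n$. The difference $\langle fg\rangle-\langle f\rangle\langle g\rangle$ is a positive multiple of
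$$\E\,(f(y)-f(y'))(g(y)-g(y'))e^{H(y)+H(y')}.$$
Put $u=y+y'$ and $v=y-y'$, so that
\begin{align*}
\cos(2\pi z\cdot y)+\cos(2\pi z\cdot y')&=2\cos(\pi z\cdot u)\cos(\pi z\cdot v),\\
\cos(2\pi z\cdot y)-\cos(2\pi z\cdot y')&=-2\sin(\pi z\cdot u)\sin(\pi z\cdot v).
\end{align*}
After expanding $f$, $g$ and the exponential, each term has exactly two factors of the second kind. We obtain a nonnegative combination of expressions $\E F(u)F(v)$, with $F$ a real function on $X$. The pair $(u,v)$ is uniform among the pairs with $u-v\in2X$. Given their common class modulo $2X$, the variables $u,v$ are independent and have the same law. Hence $\E F(u)F(v)\ge0$.
\end{proof}

\section{Proof of Theorem \ref{thm:one}}\label{sec:one}

The first inequality is the pigeonhole principle.

For the second, let $L\subset L(A)$ have rank $n-r$, and write $\Z^n/L\cong\Z^r\times T$ with $T$ finite. Let $U$ be the matrix of the projection $\Z^n\to\Z^r$, with columns $u_i$. Then $\det L=|T|\sqrt{\det UU^T}$. The sum $\sum x_ia_i$ depends only on the class of $x$ modulo $L$. So $|\Sigma(A)|$ is at most $|T|$ times the number of integer points of the zonotope $\sum_i[0,1]u_i$.

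By Stanley's formula \cite{St}, that number equals $\sum_Ig(I)$. Here $I$ runs over the linearly independent sets of columns, $g(I)$ is the greatest common divisor of the maximal minors of $U_I$, and $g(\emptyset)=1$. Each such $I$ extends to a basis $B$, and $g(I)$ divides $\det U_B$. By integrality and the Cauchy-Binet formula,
$$|\Sigma(A)|\le|T|\,2^r\sum_B|\det U_B|\le|T|\,2^r\det UU^T\le(2^r\det L)^2.$$

For the third inequality write $\rho=\rho(A)$. If all $a_i$ vanish, take $L=\Z^n$. Otherwise $\rho\le1/2$, and we consider two cases.

\medskip
{\bf Case 1.} Suppose that $G$ is finite, and put $\Lambda=L(A)^*$. Fix a nonzero, nonnegative, smooth even function $\psi$ on $\R/\Z$ supported in $[-1/16,1/16]$. Let $b=\psi*\psi/(\psi*\psi)(0)$. Then $0\le b\le1$, the support of $b$ lies in $[-1/8,1/8]$, and $1-b(u)=O(\sin^2\pi u)$. The Fourier coefficients of $b$ are nonnegative and summable, so $b(y_i)\in\mathcal C$. The first part of Lemma \ref{lem:ginibre} gives $\langle b(y_i)\rangle\ge\widehat b(0)>0$. Therefore
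$$\langle b(y_i)\rangle\ge\max\big(\widehat b(0),\,1-O(m_i)\big)\ge e^{-O(m_i)}.$$
Applying the second part repeatedly and using \eqref{eq:Z}, we get
\begin{equation}\label{eq:bump}
\Big\langle\prod_ib(y_i)\Big\rangle\ge\prod_i\langle b(y_i)\rangle\ge\rho^{O(1)}.
\end{equation}

Let $S=\Lambda\cap[-1/8,1/8]^n$. For $|u|\le1/8$ we have $\frac12\sin^2(\pi u)\ge\pi u^2$. Thus \eqref{eq:Z} and \eqref{eq:bump} give
$$|S|\ge\Theta(S)\ge\sum_{y\in S}e^{-Q(y)}\ge|G|\,Z\,\Big\langle\prod_ib(y_i)\Big\rangle\ge\rho^{O(1)}|G|.$$
On the other hand, $S+S$ lies in $[-1/4,1/4]^n$, so it maps injectively to $\Lambda/\Z^n$. It follows that
$$|S+S|\le|G|\le\rho^{-O(1)}|S|.$$
By Lemma \ref{lem:doubling}, there is a primitive $\Lambda'\subset\Lambda$ of rank $r=O(\log(1/\rho))$ with
$$\det\Lambda'\le\rho^{-O(1)}/\Theta(S)\le\rho^{-O(1)}/|G|.$$
By (F3), the lattice $L=L(A)\cap(\Lambda')^\perp$ has rank $n-r$ and determinant $|G|\det\Lambda'$. Hence $2^r\det L\le\rho^{-O(1)}$.

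\medskip
{\bf Case 2.} In general, project $A$ to the finite group $G/m!G$. This cannot decrease its concentration probability. Case 1 gives a lattice $L_m\subset L(A)+m!\Z^n$ with $2^{n-\rank L_m}\det L_m\le\rho^{-O(1)}$, uniformly in $m$. By (F4), one lattice $L$ occurs for infinitely many $m$. Since $G$ is finitely generated, $\bigcap_mm!G=0$, and so $L\subset L(A)$. \qed

\section{Proof of Theorem \ref{thm:two}}\label{sec:two}

We prove (a) and (b) together. Let $C_1$ be a large absolute constant, and let $C_0$ be large in terms of $C_1$. Set
$$N:=\lceil C_1k\rceil,\qquad\sigma^2:=\frac{n'}{4N},\qquad
\lambda:=\begin{cases}1&\mbox{in part (a)},\\100\log(16R)&\mbox{in part (b)}.\end{cases}$$
Note that $R\le2k$. In either part, the hypothesis on $n'$ ensures that
\begin{equation}\label{eq:gap}
\frac{\sigma}{2\lambda}\ge(n'/k)^{1/8}\ge2.
\end{equation}

With the notation of Section \ref{sec:lemmas}, call $a_i$ \emph{good} if $m_i\le\langle Q\rangle/n'$. At most $n'$ terms are not good. We will place all good terms in one progression.

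A \emph{configuration} $(J,s)$ is a list $(g_j)_{j\in J}$ of good terms, with repetitions allowed and $|J|\le N$, together with positive weights $s_j$ of the form
$$s_j^2=\sigma^2+h_j,\qquad h_j\ge0,\qquad\sum_jh_j\le n'/4.$$
Thus $\sum s_j^2\le n'/2$. Give $\R^J$ the norm $|z|_s^2=\sum z_j^2/s_j^2$. A subscript $s$ indicates that a quantity is computed in this norm.

Let $L_J\subset\Z^J$ be the lattice of relations among the $g_j$. For a sublattice $L\subset L_J$ and $\mu\ge1$, put
$$r(L):=|J|-\rank L,\qquad D_s(L):=\det\nolimits_s(L)\prod_js_j,$$
$$f_\mu(L):=\log D_s(L)-r(L)\log\mu.$$
By (F4), $f_\mu$ attains its minimum, and
\begin{equation}\label{eq:submod}
f_\mu(L+L')+f_\mu(L\cap L')\le f_\mu(L)+f_\mu(L').
\end{equation}

To interpret $D_s$, write $\Z^J/L\cong\Z^r\times T$ with $r=r(L)$. Let $u_j\in\Z^r$ be the image of the basis vector $e_j$, and put $M=\sum s_j^2u_ju_j^T$. The quotient norm on $\R^r=\R^J/\spn L$ is $(x^TM^{-1}x)^{1/2}$. In this norm $\Z^r$ has determinant $(\det M)^{-1/2}$. By (F2), and since the $u_j$ generate $\Z^r$,
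\begin{equation}\label{eq:D}
D_s(L)=|T|\sqrt{\det M}\ge\sigma^{r(L)}.
\end{equation}

\begin{lemma}[Inverse Step]\label{lem:inverse}
Every configuration satisfies
$$\min_{L\subset L_J}f_\lambda(L)\le\log(1/\rho)+E.$$
In part (a), $E=C_2(1+N/\log\sigma)$ for an absolute constant $C_2$ that does not depend on $C_0$ or $C_1$. In part (b), $E=\log2$.
\end{lemma}

We postpone the proof to the end of the section. Taking $C_1\ge100(1+C_2)$, and then $C_0$ so large that $\log\sigma\ge100C_2$, we have
\begin{equation}\label{eq:E}
\log(1/\rho)+E\le N/50,\qquad E=O(R).
\end{equation}

\begin{proof}(of Theorem \ref{thm:two})
Let $F(J,s):=\min_Lf_{2\lambda}(L)$. By Lemma \ref{lem:inverse} and \eqref{eq:E}, $F(J,s)\le N/50$. By \eqref{eq:gap} and \eqref{eq:D}, there is a number $1\le R_1=O(R)$ such that, in every configuration, every minimizer $L$ of $f_\lambda$ or $f_{2\lambda}$ has $r(L)\le R_1$.

Put $\eta=1/(10R_1)$. From now on we consider only configurations in which all $h_j$ are integer multiples of $\eta$. Up to relabeling there are finitely many. Fix one that maximizes
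$$F(J,s)-|J|/10.$$
The empty configuration gives the value $0$, so $|J|\le N/5$. Write $F=F(J,s)$, and set
$$s_0^2:=\sigma^2+\eta\lfloor n'/4\rfloor,\qquad\delta:=1/s_0.$$
Then $\delta\le1/\sigma$ and $\delta^2=O(R/n')$.

\begin{claim}[Extension Step]\label{claim:ext}
For every good term $g$ there are $z\in\Z^J$ and a lattice $L\subset L_J$ such that
$$g=\sum_jz_jg_j,\qquad\dist_s(z,\spn L)\le\delta,\qquad f_{2\lambda}(L)\le F+3/10.$$
\end{claim}

\begin{proof}(of Claim \ref{claim:ext})
Add a new index $0$ with $g_0=g$ and weight $s_0$. Replace each old $h_j$ by $(1-\eta)h_j$, rounded down to a multiple of $\eta$. This gives a configuration $(J',s')$. Let $\tilde s$ be the restriction of $s'$ to $J$. Since $\sigma\ge1$,
$$(1-\eta)s_j^2\le\tilde s_j^2\le s_j^2.$$
By maximality, $F(J',s')\le F+1/5$.

Let $L'$ attain $F(J',s')$, and put $L=L'\cap\Z^J$. Let $q\ge0$ generate the group of $0$-th coordinates of vectors in $L'$. We have $r(L)\le r(L')\le R_1$, where $r(L')$ is computed in $\Z^{J'}$. So \eqref{eq:D} gives
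\begin{equation}\label{eq:shrink}
D_{\tilde s}(L)\ge(1-\eta)^{R_1/2}D_s(L)\ge e^{-1/10}D_s(L).
\end{equation}

If $q=0$, then $r(L')=r(L)+1$ and $D_{s'}(L')=s_0D_{\tilde s}(L)$. By \eqref{eq:gap} and \eqref{eq:shrink}, this would give
$$F(J',s')\ge F-\tfrac1{10}+\log\frac{s_0}{2\lambda}>F+\tfrac15,$$
a contradiction.

Hence $q\ge1$, and $L'=L+\Z(qe_0-z)$ for some $z\in\Z^J$. Now $r(L')=r(L)$. Computing the distance from $qe_0-z$ to $\spn L$, we find
$$D_{s'}(L')=D_{\tilde s}(L)\sqrt{q^2+s_0^2\dist_{\tilde s}(z,\spn L)^2}.$$
Since $|\cdot|_{\tilde s}\ge|\cdot|_s$, it follows from \eqref{eq:shrink} that
$$f_{2\lambda}(L)+\tfrac12\log\big(q^2+s_0^2\dist_s(z,\spn L)^2\big)\le F+\tfrac3{10}.$$
But $f_{2\lambda}(L)\ge F$ and $e^{3/5}<2$. Therefore $q=1$, and all three assertions follow.
\end{proof}

The lattice in the claim depends on $g$. To remove this dependence, let $L_*$ minimize $f_\lambda$ in our fixed configuration.

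\begin{claim}\label{claim:common}
If $f_{2\lambda}(L)\le F+3/10$, then $\spn L\subset\spn L_*$.
\end{claim}

\begin{proof}(of Claim \ref{claim:common})
Since $f_{2\lambda}(L\cap L_*)\ge F$, inequality \eqref{eq:submod} gives
$$f_{2\lambda}(L+L_*)\le f_{2\lambda}(L_*)+3/10.$$
Since $f_\lambda(L+L_*)\ge f_\lambda(L_*)$, we also have
$$f_{2\lambda}(L+L_*)\ge f_{2\lambda}(L_*)+\big(r(L_*)-r(L+L_*)\big)\log2.$$
As $\log2>3/10$, the lattices $L_*$ and $L+L_*$ have the same rank.
\end{proof}

Let $\Gamma=\Z^J/L_*\cong\Z^r\times T$, where $r\le R_1$. Define
$$\phi(z+L_*):=\sum_jz_jg_j,\qquad\|z+L_*\|:=\delta^{-1}\dist_s(z,\spn L_*).$$
By the two claims, the resulting progression $P$ contains every good term.

We next check properness. Let $z\in L_J\setminus L_*$. Then $z\notin\spn L_*$, for otherwise $L_*+\Z z$ would have the same rank as $L_*$ and a smaller determinant. Thus
$$0\le f_\lambda(L_*+\Z z)-f_\lambda(L_*)=\log\big(\lambda\dist_s(z,\spn L_*)\big).$$
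So every nonzero element of $\ker\phi$ has norm at least $1/(\lambda\delta)\ge4/(\sigma\delta)\ge4$, and $P$ is proper.

The class $\bar e_j$ of $e_j$ has norm at most $1/(\sigma\delta)$. As $g_j$ is good, some $\gamma\in B_1$ has $\phi(\gamma)=\phi(\bar e_j)$. Then $\bar e_j-\gamma$ is an element of $\ker\phi$ of norm at most $2/(\sigma\delta)$, so it is zero. Hence $B_1$ generates $\Gamma$.

It remains to count points. Put $D=D_s(L_*)$. By Lemma \ref{lem:inverse},
\begin{equation}\label{eq:Dbound}
D\le e^E\rho^{-1}\lambda^r.
\end{equation}
If $r=0$, then $|B_t|=|T|=D$, which gives both size bounds. Suppose that $r\ge1$. In the norm $\|\cdot\|$, the lattice $\Z^r$ has determinant $|T|/(\delta^rD)$, by \eqref{eq:D}. It contains $r$ independent vectors of length at most $1$, so rounding along their Gram-Schmidt basis bounds its covering radius by $\sqrt r/2$. The Voronoi cells of its points of norm at most $t$ therefore lie in a ball of radius $t+\sqrt r/2$. A ball of radius $x$ has volume at most $(5x/\sqrt r)^r$, and we conclude that
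$$|B_t|\le e^E\rho^{-1}\Big(5\lambda\delta\Big(\frac t{\sqrt r}+\frac12\Big)\Big)^r.$$

For (b), take $t=1$ and recall that $\delta^2=O(R/n')$. The inequality $\beta\le1$ holds when $C_0$ is large, since $R\le2k$. For (a), we have $\lambda=1$ and $r,E=O(R)$, so the right-hand side is at most
$$e^{O(R)}\rho^{-1}(R/r)^{r/2}\big((R+t^2)/n'\big)^{r/2}.$$
Since $(R/r)^r\le e^R$, this is the required bound.
\end{proof}

We now return to the Inverse Step.

\begin{proof}(of Lemma \ref{lem:inverse})
Put $Q'(\xi)=\pi\sum_js_j^2\|\xi(g_j)\|_{\R/\Z}^2$. We have $\frac12\sin^2(\pi u)\ge2\|u\|_{\R/\Z}^2$, and all $g_j$ are good. Hence
$$\langle Q'\rangle\le\frac\pi2\sum_js_j^2\,\frac{\langle Q\rangle}{n'}\le\langle Q\rangle.$$
By Jensen's inequality and \eqref{eq:Z},
$$\int e^{-Q'}d\xi=Z\langle e^{Q-Q'}\rangle\ge Z\ge\rho.$$
Orthogonality of characters and Poisson summation on $\Z$ now give
\begin{equation}\label{eq:walk}
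\Theta_s(L_J)=\int\prod_j\Big(s_j\sum_{m\in\Z}e^{-\pi s_j^2(\xi(g_j)+m)^2}\Big)d\xi\ge\rho\prod_js_j.
\end{equation}
So any bound of the form $\Theta_s(L_J)\le K/\det_sL$ yields $D_s(L)\le K/\rho$.

\medskip
{\bf Part (a).} Here the implied constants do not depend on $C_0,C_1$. By Lemma \ref{lem:mass}(i) and \eqref{eq:walk}, some $L\subset L_J$ has $D_s(L)\le e^{O(N)}$. Put $\mu=\sqrt\sigma$, and let $L_1$ minimize $f_\mu$. It is primitive in $L_J$, and by \eqref{eq:D},
$$r(L_1)\log\mu\le f_\mu(L_1)\le O(N).$$

Let $\Lambda'$ be a primitive sublattice of rank $j$ in the dual of $L_1$. Comparing the values of $f_\mu$ at $L_1$ and at $L_1\cap(\Lambda')^\perp$, and using (F3), we get $\det_s\Lambda'\ge\mu^j$. The same bound follows for sublattices that are not primitive. Lemma \ref{lem:sparse} and (F1) therefore give
$$\Theta_s(L_1)=\Theta_s(L_1^*)/\det\nolimits_sL_1\le e^{O(1+N/\log\sigma)}/\det\nolimits_sL_1.$$
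The quotient $L_J/L_1$ has rank at most $r(L_1)=O(N/\log\sigma)$. By Lemma \ref{lem:mass}(i), some lattice $L$ with $L_1\subset L\subset L_J$ satisfies
$$\Theta_s(L_J/L_1)\le e^{O(N/\log\sigma)}\det\nolimits_sL_1/\det\nolimits_sL.$$
Multiplying these two bounds and using (F2) and \eqref{eq:walk}, we obtain $D_s(L)\le e^{O(1+N/\log\sigma)}/\rho$, as required.

\medskip
{\bf Part (b).} Apply Lemma \ref{lem:mass}(ii) to the dual of $L_J$. By (F1) and (F3), there is $L\subset L_J$ with
$$\Theta_s(L_J)\le2w(\rank L_J-\rank L)/\det\nolimits_sL.$$
Put $r=r(L)\le N$. As $w$ is increasing, \eqref{eq:D} and \eqref{eq:walk} give
$$\sigma^r\le D_s(L)\le2w(r)/\rho.$$
The hypothesis of (b) implies $\sigma\ge100\log(2N)\,(n'/k)^{1/8}$, so $r\le8R$. Hence $w(r)\le\lambda^r$, and $f_\lambda(L)\le\log(2/\rho)$.
\end{proof}

\section{Three consequences}\label{sec:cons}

In this section $k,R,\beta$ are defined from $\rho$ and $n'$ as in Theorem \ref{thm:two}, and we assume that
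$$C_0k\log^4(2k)\le n'\le n.$$

First, ellipsoids can be replaced by boxes at the cost of a power of $R$ in each dimension.

\begin{corollary}[Inverse theorem with GAPs]\label{cor:gap}
Let $A$ be a real sequence with $\rho(A)\ge\rho$. Then all but at most $n'$ of its terms lie in a symmetric GAP, not necessarily proper, of rank $r=O(R)$ and volume at most
$$2\rho^{-1}\big(O(R^6)/n'\big)^{r/2}.$$
\end{corollary}

\begin{proof}(of Corollary \ref{cor:gap})
In the proof of part (b) we have $T=0$, and the dual of $(\Z^r,\|\cdot\|)$ has determinant $\delta^rD$. By Minkowski's second theorem and Mahler's basis theorem, this dual has a basis $b_1,\dots,b_r$ whose lengths $N_j$ have product at most $r^{2r}\delta^rD$. In the basis of $\Z^r$ dual to $(b_j)$, the $j$-th coordinate of a point of $B_1$ is at most $N_j$ in absolute value. Since $B_1$ generates $\Z^r$, every $N_j$ is at least $1$. Thus $P$ lies in a symmetric GAP of volume at most $\prod_j(2N_j+1)\le(3r^2\delta)^rD$. Now use \eqref{eq:Dbound}.
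\end{proof}

Next, the structure is precise enough for counting, in the spirit of \cite{FJLS}.

\begin{corollary}[Counting concentrated sequences]\label{cor:count}
Let $p>2/\rho$ be prime. The number of $A\in(\Z/p\Z)^n$ with $\rho(A)\ge\rho$ is at most
$$2^np^{n'}(pn)^{O(k)}\max\big(1,\,2\rho^{-1}\sqrt\beta\,\big)^n.$$
\end{corollary}

\begin{proof}(of Corollary \ref{cor:count})
Choose $L_*$ by a fixed rule. Then $P$ is determined by the values $g_j$ and $h_j$. Each $h_j$ has $O(n^2)$ possible values, so there are $(pn)^{O(k)}$ choices of $P$. If $r=0$, then $P$ is a subgroup of size at most $2/\rho<p$, so $P=\{0\}$. Otherwise $|P|\le2\rho^{-1}\sqrt\beta$. The exceptional positions and their values can be chosen in at most $2^np^{n'}$ ways.
\end{proof}

Finally we return to the model of \cite{Ng}. For even $n$, define $\rho^*(A)$ like $\rho(A)$, but with $x$ uniform among the $(0,1)$ vectors of sum $n/2$. The following extends Nguyen's inverse theorem for $\rho^*$ beyond the polynomial range, and keeps his observation that the rank is at least $2$.

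\begin{corollary}[Inverse theorem for $\rho^*$]\label{cor:slice}
Let $A$ be a real sequence in which every value occurs fewer than $n-n'$ times, and take $\rho=\rho^*(A)/\sqrt{2n}$. Then all but at most $n'$ terms of $A$ lie in an ellipsoidal progression of rank $2\le r=O(R)$ and size
$$O\Big(\frac{\sqrt n}{\rho^*(A)}\,\beta^{r/2}\Big)=O\Big(\frac{\sqrt n\,R\log^2(2R)}{\rho^*(A)\,n'}\Big).$$
\end{corollary}

\begin{proof}(of Corollary \ref{cor:slice})
The sequence of points $(a_i,1)\in\R\times\Z$ has concentration probability at least $2^{-n}\binom n{n/2}\rho^*(A)\ge\rho$. Apply Theorem \ref{thm:two}(b) to it. The progression contains two linearly independent points $(a_i,1)$ and $(a_j,1)$, so its rank is at least $2$. Project it to the first coordinate.
\end{proof}

\begin{thebibliography}{99}
\bibitem{EGZ} Yu. Eliseeva, F. G\"otze and A. Zaitsev, \emph{Arak inequalities for concentration functions and the Littlewood-Offord problem}, Theory Probab. Appl. 62 (2018).
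\bibitem{E} P. Erd\H{o}s, \emph{On a lemma of Littlewood and Offord}, Bull. Amer. Math. Soc. 51 (1945).
\bibitem{FJLS} A. Ferber, V. Jain, K. Luh and W. Samotij, \emph{On the counting problem in inverse Littlewood-Offord theory}, J. London Math. Soc. 103 (2021).
\bibitem{Gi} J. Ginibre, \emph{General formulation of Griffiths' inequalities}, Comm. Math. Phys. 16 (1970).
\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. 201 (2025).
\bibitem{Gr} D. Grayson, \emph{Reduction theory using semistability}, Comment. Math. Helv. 59 (1984).
\bibitem{GMT} B. Green, F. Manners and T. Tao, \emph{Sumsets and entropy revisited}, Random Structures Algorithms 66 (2025).
\bibitem{H} G. Hal\'asz, \emph{Estimates for the concentration function of combinatorial number theory and probability}, Period. Math. Hungar. 8 (1977).
\bibitem{HSW} X. Hu, Z. Song and X. Wu, \emph{Sharp singularity asymptotics for discrete random matrices}, arXiv:2609.39463.
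\bibitem{JSS1} V. Jain, A. Sah and M. Sawhney, \emph{Singularity of discrete random matrices}, Geom. Funct. Anal. 31 (2021).
\bibitem{JSS2} V. Jain, A. Sah and M. Sawhney, \emph{Anticoncentration versus the number of subset sums}, Adv. Comb. (2021).
\bibitem{KW} J. Kiefer and J. Wolfowitz, \emph{The equivalence of two extremum problems}, Canad. J. Math. 12 (1960).
\bibitem{KL} B. Klartag and J. Lehec, \emph{Affirmative resolution of Bourgain's slicing problem using Guan's bound}, Geom. Funct. Anal. 35 (2025).
\bibitem{LR} S. Lovett and O. Regev, \emph{A counterexample to a strong variant of the polynomial Freiman-Ruzsa conjecture in Euclidean space}, Discrete Anal. (2017).
\bibitem{M} F. Manners, \emph{Formulations of the PFR conjecture over $\Z$}, Math. Proc. Cambridge Philos. Soc. (2019).
\bibitem{NPSW} J. Nederlof, J. Pawlewicz, C. Swennenhuis and K. W\k{e}grzycki, \emph{A faster exponential time algorithm for bin packing with a constant number of bins via additive combinatorics}, SIAM J. Comput. 52 (2023).
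\bibitem{Ng} H. Nguyen, \emph{On the singularity of random combinatorial matrices}, SIAM J. Discrete Math. 27 (2013).
\bibitem{NV} H. Nguyen and V. Vu, \emph{Optimal inverse Littlewood-Offord theorems}, Adv. Math. 226 (2011).
\bibitem{RS} O. Regev and N. Stephens-Davidowitz, \emph{A reverse Minkowski theorem}, Ann. of Math. 199 (2024).
\bibitem{RV} M. Rudelson and R. Vershynin, \emph{The Littlewood-Offord problem and invertibility of random matrices}, Adv. Math. 218 (2008).
\bibitem{St} R. Stanley, \emph{A zonotope associated with graphical degree sequences}, in Applied Geometry and Discrete Mathematics, Amer. Math. Soc., 1991.
\bibitem{TV1} T. Tao and V. Vu, \emph{Inverse Littlewood-Offord theorems and the condition number of random discrete matrices}, Ann. of Math. 169 (2009).
\bibitem{TV2} T. Tao and V. Vu, \emph{A sharp inverse Littlewood-Offord theorem}, Random Structures Algorithms 37 (2010).
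\bibitem{Ti} K. Tikhomirov, \emph{Singularity of random Bernoulli matrices}, Ann. of Math. 191 (2020).
\end{thebibliography}

\end{document}
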